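\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Interaction Estimates and Time-Decay Rates for the One-Dimensional Defocusing Wave and Klein--Gordon Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite-energy solutions of the defocusing wave equation $u_{tt}-u_{xx}+|u|^{p-1}u=0$ decay in $L^\infty(\R)$, by the works of Lindblad--Tao \cite{LT} and Wei--Yang \cite{WY}, but those works give no power rate in the energy class. We prove an interaction Morawetz inequality for this equation. For every $p>1$ and every solution with finite energy $E$ and momentum $P$,
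\[
\iint_{\R^2}\Bigl[|u|^{2p+2}+(u_t^2-u_x^2)^2\Bigr]\,dx\,dt\le C_p(E^2-P^2),
\]
and the exponent $2p+2$ cannot be lowered. It follows that the average of $\|u(t)\|_{L^\infty}$ over any time interval of length $T$ is $O(T^{-1/(2p+4)})$. We also obtain integrated local energy decay. For the defocusing Klein--Gordon equation we prove $\iint|u|^{p+7}\,dx\,dt\le C_pE^4$, so that all finite-energy solutions tend to zero uniformly, for every $p>1$. The proofs use a half-space interaction functional for corrected characteristic modes, following He--Huang--Liu--Xu \cite{HHLX}. For the wave equation, the correction is an average of the stress--energy potential over null rectangles whose sides are selected by a variational principle.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}
We study the one-dimensional defocusing equation
\begin{equation}\label{eq}
u_{tt}-u_{xx}+mu+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R,
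\end{equation}
with initial data
\begin{equation}\label{data}
(u,u_t)|_{t=0}=(u_0,u_1).
\end{equation}
Here $u$ is real-valued, $p>1$, and $m=0$ (wave equation) or $m=1$ (Klein--Gordon equation). The energy and the momentum are
\[
E=\int_\R\Bigl[\frac12u_t^2+\frac12u_x^2+F(u)\Bigr]dx,\qquad P=-\int_\R u_tu_x\,dx,\qquad F(u):=\frac m2u^2+\frac{|u|^{p+1}}{p+1}.
\]
When $m=0$, free waves do not decay, so any decay is a nonlinear effect. Lindblad and Tao \cite{LT} proved that finite-energy solutions nevertheless satisfy
\begin{equation}\label{LT}
\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{L^\infty}\,dt=0.
\end{equation}
Wei and Yang \cite{WY} showed that $\|u(t)\|_{L^\infty}\to0$, and obtained a power rate when a spatially weighted energy of the data is finite. When $m=1$, Nakanishi \cite{Nak} proved scattering in the energy space for $p>5$. The cubic case has been analyzed for small localized data \cite{Del,LS}.

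These results leave two questions which, to our knowledge, have remained open. The first is whether \eqref{LT} holds at a power rate for all finite-energy data. The proof in \cite{LT} passes through Rademacher's differentiation theorem and gives no power of $T$, and the rate in \cite{WY} requires weights. The second is whether large solutions of the Klein--Gordon equation decay when the power is too low for scattering, for example when $p=3$. For the defocusing Schr\"odinger equation, such questions are answered by interaction Morawetz inequalities \cite{CKSTT,CGT,PV,Vis}. These are unweighted, translation-invariant space-time bounds. We know of no earlier bound of this kind for \eqref{eq} that covers all $p>1$.

In this paper we prove such bounds and answer both questions, with no smallness or localization assumption. For $m=0$ we show that
\[
\iint_{\R^2}|u|^{2p+2}\,dx\,dt\le C_p(E^2-P^2),\qquad
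\frac1T\int_{t_0}^{t_0+T}\|u(t)\|_{L^\infty}\,dt\le C_p\Bigl(\frac{E^3}{T}\Bigr)^{\frac1{2p+4}} .
\]
The first inequality is invariant under translations, scaling and Lorentz boosts, and its exponent is sharp. For $m=1$ we show that $u\in L^{p+7}(\R^2)$ and $\|u(t)\|_{L^\infty}\to0$.

Our starting point is the method by which He, Huang, Liu and Xu \cite{HHLX} obtained decay rates toward rarefaction waves for the compressible Navier--Stokes equations. They pair the two characteristic families in a half-space functional, correct the characteristic densities so that the errors can be absorbed, and conclude by one-dimensional interpolation. For \eqref{eq} the natural densities are the left- and right-moving energies $e_-$ and $e_+$, and one finds formally
\begin{equation}\label{formal}
\frac d{dt}\int_\R e_-(x)\Bigl(\int_{-\infty}^xe_+(y)\,dy\Bigr)dx+\frac12\int_\R\Bigl[\frac14Q^2-F(u)^2\Bigr]dx=0,\qquad Q:=u_t^2-u_x^2.
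\end{equation}
Two difficulties arise. First, the bracket has no sign, and the quantity $F(u)^2$ that we want to control enters with the wrong one. Second, although the virial identity shows that $\frac12Q$ exceeds $F(u)$ on average, for $m=0$ the average must cover several periods of the local oscillation. The size of a period depends on the amplitude and its shape on the local velocity. No fixed average is adapted to all of them, and averaging $e_\pm$ at a variable scale destroys their conservation laws.

To treat $m=0$, we correct a potential for the densities instead of the densities themselves. The stress--energy tensor is encoded in the Hessian of a function $\Psi$, and the bracket in \eqref{formal} is $\det D^2\Psi$. Any modification of $\Psi$ again produces exactly conserved densities. We average $\Psi$ over a null rectangle with half-sides $r_1,r_2$, add the penalty $\kappa(r_1r_2)^{-2/(p-1)}$, and minimize in $(r_1,r_2)$. At a minimizer, both characteristic energies in the rectangle are large in scale-invariant units, and they dominate the error in the virial identity. The resulting function $\Phi$ is convex and satisfies $\det D^2\Phi\ge c|u|^{2p+2}$ at every point.

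For $m=1$ the mass provides a fixed scale, but the virial identity leaves no margin in the quadratic terms. We use a fixed band-limited average and show that the remaining error is either of favorable sign or controlled by the deficit in a Cauchy--Schwarz inequality.

We mention some related work. Half-space functionals go back to Glimm \cite{Glimm} and Bony \cite{Bony}. The method of \cite{HHLX} was extended to general viscous systems in \cite{HHLX2}; both papers concern small perturbations. Serre \cite{Serre} bounds the determinant of a divergence-free tensor when the tensor is positive semidefinite, which fails for \eqref{eq}. Combining the stress--energy tensor with the virial identity is due to Morawetz \cite{Mor}, and Shen \cite{Shen} used the energies $e_\pm$ to study concentration near the light cone. For dispersive equations, interaction functionals with a time-dependent scale appear in the work of Dodson \cite{Dod}, and with corrected densities in the work of Ifrim and Tataru \cite{IT}. Our argument for $m=1$ is close in spirit to that of Planchon and Vega \cite{PV}. The variational choice of the averaging rectangle appears to be new.

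Section~\ref{sec2} introduces the potential $\Psi$ and states the main results, Theorems~\ref{thmW} and~\ref{thmKG}. Section~\ref{sec3} proves the local convexity estimate. Section~\ref{sec4} constructs the corrected modes and records the half-space identity. Section~\ref{sec5} contains the interaction estimate for $m=1$, and Section~\ref{sec6} completes the proofs.

\section{Characteristic energies and main results}\label{sec2}
Throughout, $C,c>0$ denote constants that depend only on $p$, and
\[
\theta:=\frac2{p+1}\in(0,1),\qquad \sigma:=\frac2{p-1}.
\]
We use the null coordinates $z=(z_1,z_2)=\bigl(\frac{t+x}2,\frac{t-x}2\bigr)$. Thus
\[
\p_1=\p_t+\p_x,\qquad \p_2=\p_t-\p_x,\qquad dx\,dt=2\,dz,\qquad Q=\p_1u\,\p_2u,
\]
and \eqref{eq} reads $\p_1\p_2u=-F'(u)$. The symbols $\nabla$ and $D^2$ refer to these coordinates, and $D^2g[V]$ is the Hessian of $g$ evaluated on $(V,V)$.

\subsection{Characteristic energy densities}
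It is classical that for data with $E<\infty$ the problem \eqref{eq}--\eqref{data} has a unique global solution; see \cite{Str,LT}. This solution is bounded and continuous, and
\[
u_t,\,u_x\in C(\R;L^2),\qquad F(u)\in C(\R;L^1).
\]
We call it a finite-energy solution, and we write $F$ for $F(u)$. Since $F'(u)$ is bounded, $\p_1u$ is Lipschitz in $z_2$ for almost every $z_1$, and symmetrically for $\p_2u$. The product rule therefore gives, in the sense of distributions,
\begin{equation}\label{cons}
\p_2\Bigl[\frac12(\p_1u)^2\Bigr]+\p_1F=0,\qquad \p_1\Bigl[\frac12(\p_2u)^2\Bigr]+\p_2F=0,
\end{equation}
and the virial identity
\begin{equation}\label{vir}
\frac12Q-F=\frac{1-\theta}2|u|^{p+1}+\frac14\p_1\p_2(u^2).
\end{equation}
Define the characteristic energies and their fluxes by
\begin{equation}\label{epm}
\begin{aligned}
e_-&:=\tfrac14(\p_1u)^2+\tfrac12F,&\qquad j_-&:=-\tfrac14(\p_1u)^2+\tfrac12F,\\
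e_+&:=\tfrac14(\p_2u)^2+\tfrac12F,&\qquad j_+&:=\tfrac14(\p_2u)^2-\tfrac12F.
\end{aligned}
\end{equation}
Then $e:=e_-+e_+$ is the energy density, and \eqref{cons} is equivalent to $\p_te_\pm+\p_xj_\pm=0$. The quantities
\[
E_\pm:=\int_\R e_\pm\,dx=\frac{E\pm P}2
\]
are conserved, and $4E_-E_+=E^2-P^2$.

\begin{Lem}\label{lemPsi}
There is a function $\Psi\in C^1(\R^2)\cap W^{2,1}_{\rm loc}(\R^2)$ such that
\begin{equation}\label{Psi}
\p_i^2\Psi=\frac12(\p_iu)^2\quad(i=1,2),\qquad \p_1\p_2\Psi=-F,\qquad \nabla\Psi\in[0,E_-]\times[0,E_+].
\end{equation}
Moreover, for all $z,z'\in\R^2$, $t\in\R$ and $q\ge2$,
\begin{equation}\label{interp}
|u(z)-u(z')|^2\le CE|z-z'|,\qquad \|u(t)\|_{L^\infty}^{q+2}\le C_qE\int_\R|u(t,x)|^q\,dx.
\end{equation}
\end{Lem}

\begin{proof}
Let $A:=\int_{-\infty}^xe_-\,dy$ and $B:=\int_x^\infty e_+\,dy$. These are continuous functions with values in $[0,E_-]$ and $[0,E_+]$. Since $j_\pm\in L^\infty_tL^1_x$, we have $A_t=-j_-$ and $B_t=j_+$. Hence
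\[
\p_1A=\tfrac12(\p_1u)^2,\qquad \p_2A=\p_1B=-F,\qquad \p_2B=\tfrac12(\p_2u)^2,
\]
so $(A,B)$ is the gradient of a function $\Psi$ satisfying \eqref{Psi}.

H\"older continuity in $x$ follows from $\|u_x\|_{L^2}^2\le2E$. For continuity in $t$, apply $\|g\|_{L^\infty}^2\le\|g\|_{L^2}\|g_x\|_{L^2}$ to $g=u(t)-u(s)$ and use $\|u_t\|_{L^2}^2\le2E$. The second inequality in \eqref{interp} follows by integrating $\p_x|u|^{q/2+1}$ and applying Cauchy--Schwarz.
\end{proof}

\subsection{Main results}

\begin{Thm}\label{thmW}
Let $m=0$ and $p>1$. Every finite-energy solution of \eqref{eq} satisfies the interaction estimate
\begin{equation}\label{main1}
\iint_{\R^2}\Bigl[|u|^{2p+2}+(u_t^2-u_x^2)^2\Bigr]\,dx\,dt\le C(E^2-P^2)
\end{equation}
and the integrated local decay estimate
\begin{equation}\label{main2}
\sup_{x\in\R}\int_\R|u(t,x)|^{p+1}\,dt+\operatorname*{ess\,sup}_{x\in\R}\int_\R e(t,x)\,dt\le CE.
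\end{equation}
Moreover, for all $t_0\in\R$ and $T>0$,
\begin{equation}\label{main3}
\int_\R\|u(t)\|_{L^\infty}^{2p+4}\,dt\le CE^3,\qquad
\frac1T\int_{t_0}^{t_0+T}\|u(t)\|_{L^\infty}\,dt\le C\Bigl(\frac{E^3}T\Bigr)^{\frac1{2p+4}}.
\end{equation}
\end{Thm}

\begin{Thm}\label{thmKG}
Let $m=1$ and $p>1$. Every finite-energy solution of \eqref{eq} satisfies
\begin{equation}\label{main4}
\iint_{\R^2}|u|^{p+7}\,dx\,dt\le CE^4,\qquad \int_\R\|u(t)\|_{L^\infty}^{p+9}\,dt\le CE^5.
\end{equation}
In particular, $\|u(t)\|_{L^q}\to0$ as $t\to\pm\infty$ for every $q\in(2,\infty]$.
\end{Thm}

\begin{Rem}
The exponent $2p+2$ in \eqref{main1} is sharp. Take $u_1=0$, and let $u_0$ equal $1$ on $[-L,L]$ and decrease linearly to $0$ within distance one. Then $E\simeq L$ for large $L$. On the set $|x|+|t|<L$ the solution is a fixed nonzero periodic function of $t$, so $\iint|u|^q\gtrsim L^2$. The scaling $u\mapsto\lambda^\sigma u(\lambda t,\lambda x)$ multiplies the energy by $\lambda^{(p+3)/(p-1)}$. Rescaling to unit energy gives solutions with
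\[
\iint|u|^q\,dx\,dt\gtrsim L^{2(2p+2-q)/(p+3)}.
\]
Thus for $q<2p+2$ the $L^q(\R^2)$ norm is not bounded by any function of $E$.
\end{Rem}

\begin{Rem}
We do not claim that the exponents in \eqref{main3} or \eqref{main4} are optimal. The rate exponent $1/(2p+4)$ in \eqref{main3} cannot be replaced by one larger than $1/(p+1)$. Indeed, the boost $u(z_1,z_2)\mapsto u(Lz_1,z_2/L)$ of a fixed nonzero solution has energy $\simeq L$ and amplitude $\gtrsim1$ during a time $\simeq L$. After rescaling to unit energy, it has amplitude $\gtrsim T^{-1/(p+1)}$ during a time $T\simeq L^{2(p+1)/(p+3)}$.
\end{Rem}

\section{Local convexity estimates}\label{sec3}
In this section $m=0$.

\subsection{Averages over null rectangles}
Fix an integer $N\ge3$ with $N\ge\frac{p+3}{p-1}$. The latter condition is equivalent to
\begin{equation}\label{N}
N-1\ge\theta(N+1),\qquad\text{that is,}\qquad (1-\theta)(N+1)\ge2.
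\end{equation}
On the square $S=[-1,1]^2$, put
\[
w_i(y):=1-y_i^2,\qquad W:=w_1w_2,\qquad \rho:=c_NW^N,
\]
where $c_N$ is chosen so that $\int_S\rho\,dy=1$. Extended by zero, $\rho$ is of class $C^2$. We write $r\circ y=(r_1y_1,r_2y_2)$. For $\kappa\ge1$ and $\eps>0$, define on $\R^2\times(0,\infty)^2$
\begin{equation}\label{H}
\HH(z,r):=\int_S\Psi(z+r\circ y)\rho(y)\,dy+\kappa(r_1r_2)^{-\sigma}+\frac\eps2\bigl(|z|^2+|r|^2\bigr).
\end{equation}
The last term ensures that $\HH(z,\cdot)$ attains its minimum, and $\eps$ will be sent to zero in Section~\ref{sec6}. Since $\Psi\in W^{2,1}_{\rm loc}$ and $\rho$ is bounded, mollifying $\Psi$ shows that $\HH\in C^2$ and that it may be differentiated twice under the integral sign.

\subsection{Convexity at critical scales}

\begin{Prop}\label{propconv}
There is $\kappa\ge1$, depending only on $p$, with the following property. If $\eps>0$ and $\nabla_r\HH(z,r)=0$, then the Hessian of $\HH$ in all four variables satisfies
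\begin{equation}\label{hess}
D^2\HH(z,r)[(r\circ h,r\circ k)]\ge c\,(r_1r_2)^{-\sigma}\bigl(|h|^2+|k|^2\bigr)\qquad\forall\,h,k\in\R^2,
\end{equation}
and
\begin{equation}\label{amp}
|u(z)|^{p-1}\,r_1r_2\le C.
\end{equation}
\end{Prop}

\begin{proof}
In Steps 1--4 the constants do not depend on $\kappa$.

\medskip
\noindent\textbf{Step 1.} We rescale the rectangle to $S$. Let
\[
\Lambda:=(r_1r_2)^\sigma,\qquad v(y):=\Lambda^{1/2}u(z+r\circ y),\qquad \Theta(y):=\Lambda\Psi(z+r\circ y),\qquad \eps_i:=\eps\Lambda r_i^2.
\]
Because $\Lambda^{(p-1)/2}=r_1r_2$, we have
\begin{equation}\label{scaled}
\p_1\p_2v=-|v|^{p-1}v,\qquad \p_i^2\Theta=\frac12(\p_iv)^2,\qquad \p_1\p_2\Theta=-\frac\theta2|v|^{p+1},
\end{equation}
and the virial identity \eqref{vir} becomes
\begin{equation}\label{vir0}
|v|^{p+1}=\p_1v\,\p_2v-\frac12\p_1\p_2(v^2).
\end{equation}
The function $\mathcal G(h,k):=\Lambda\HH(z+r\circ h,\,r+r\circ k)$ equals
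\begin{equation}\label{G}
\int_S\Theta(y+h+k\circ y)\rho\,dy+\kappa\bigl[(1+k_1)(1+k_2)\bigr]^{-\sigma}
+\sum_{i=1}^2\frac{\eps_i}2\Bigl[\Bigl(\frac{z_i}{r_i}+h_i\Bigr)^2+(1+k_i)^2\Bigr].
\end{equation}
We know that $\nabla_k\mathcal G(0,0)=0$. We must prove that $D^2\mathcal G(0,0)\ge c\,\mathrm{Id}$ and $|v(0)|\le C$.

\medskip
\noindent\textbf{Step 2.} Since $y_i\rho=-\p_i(w_i\rho)/(2N+2)$, integration by parts and \eqref{scaled} give
\[
\int_Sy_i\,\p_i\Theta\,\rho\,dy=\frac1{4(N+1)}\int_S(\p_iv)^2w_i\rho\,dy=:K_i.
\]
The condition $\nabla_k\mathcal G(0,0)=0$ therefore reads
\begin{equation}\label{crit}
K_i+\eps_i=\kappa\sigma,\qquad i=1,2.
\end{equation}

\medskip
\noindent\textbf{Step 3.} Set
\[
X:=\int_S|v|^{p+1}W^{N+1}\,dy,\qquad Y:=\int_Sv^2W^{N-1}\,dy.
\]
By \eqref{N} we have $W^{N-1}\le W^{\theta(N+1)}$, so H\"older's inequality gives $Y\le CX^\theta$. Test \eqref{vir0} against $W^{N+1}$, and note that
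\[
2W|\p_1v\,\p_2v|\le w_1(\p_1v)^2+w_2(\p_2v)^2,\qquad |\p_1\p_2W^{N+1}|\le CW^{N-1}.
\]
Together with \eqref{crit}, this yields $X\le C\kappa+CY\le C\kappa+CX^\theta$. Since $X$ is finite, $\theta<1$ and $\kappa\ge1$, we conclude that
\begin{equation}\label{XY}
X\le C\kappa,\qquad Y\le C\kappa^\theta.
\end{equation}

\medskip
\noindent\textbf{Step 4.} Fix $h,k\in\R^2$ and let $V=V(y):=h+k\circ y$. By \eqref{scaled} and \eqref{vir0},
\begin{align}
D^2\Theta[V]&=\frac12\sum_{i=1}^2V_i^2(\p_iv)^2-\theta V_1V_2|v|^{p+1}\notag\\
&=\frac{1-\theta}2\sum_{i=1}^2V_i^2(\p_iv)^2+\frac\theta2\bigl(V_1\p_1v-V_2\p_2v\bigr)^2+\frac\theta2V_1V_2\,\p_1\p_2(v^2).\label{square}
\end{align}
We integrate \eqref{square} against $\rho$ and discard the middle term. For the last term, we integrate by parts twice and use
\[
|\p_1\p_2(V_1V_2\rho)|\le C(|h|^2+|k|^2)W^{N-1}.
\]
By \eqref{XY}, its contribution is at least $-C\kappa^\theta(|h|^2+|k|^2)$.

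For the first term, \eqref{N} implies $\frac{1-\theta}2\ge\frac{w_i}{8(N+1)}$, and $|y_i|\le1$ implies $V_i^2\ge\frac12h_i^2-k_i^2$. Hence
\[
\frac{1-\theta}2\int_SV_i^2(\p_iv)^2\rho\,dy\ge\frac1{8(N+1)}\int_SV_i^2(\p_iv)^2w_i\rho\,dy\ge\frac{K_i}2\Bigl(\frac12h_i^2-k_i^2\Bigr).
\]
The Hessian of the second term of \eqref{G} at the origin is
\[
\kappa\bigl[\sigma^2(k_1+k_2)^2+\sigma|k|^2\bigr]\ge\kappa\sigma|k|^2,
\]
and that of the third is at least $\sum_i\eps_ih_i^2$. Adding these contributions and using \eqref{crit}, we obtain
\begin{align*}
D^2\mathcal G(0,0)[(h,k)]&\ge\sum_{i=1}^2\Bigl[\Bigl(\frac{K_i}4+\eps_i\Bigr)h_i^2+\Bigl(\kappa\sigma-\frac{K_i}2\Bigr)k_i^2\Bigr]-C\kappa^\theta\bigl(|h|^2+|k|^2\bigr)\\
&\ge\Bigl(\frac{\kappa\sigma}4-C\kappa^\theta\Bigr)\bigl(|h|^2+|k|^2\bigr).
\end{align*}
As $\theta<1$, we may fix $\kappa$ so large that the last coefficient is at least $1$. This proves \eqref{hess}.

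\medskip
\noindent\textbf{Step 5.} Now $\kappa$ depends only on $p$. On $S':=[-\frac12,\frac12]^2$ the weights $w_i$ are bounded below. Thus \eqref{crit} and \eqref{XY} bound $\nabla v$ in $L^2(S')$ and $v$ in $L^{p+1}(S')$. The fundamental theorem of calculus in each variable, together with $|\p_1\p_2v|=|v|^p$, gives
\[
|v(0)|\le C\int_{S'}\bigl(|v|+|\p_1v|+|\p_2v|+|\p_1\p_2v|\bigr)\,dy\le C.
\]
This is \eqref{amp}.
\end{proof}

\section{Corrected characteristic modes and the half-space identity}\label{sec4}
\subsection{The corrected potential}
Let $m=0$, and fix $\kappa$ as in Proposition~\ref{propconv}.

\begin{Prop}\label{propPhi}
For every $\eps>0$, the function $\Phi(z):=\min_r\HH(z,r)$ belongs to $C^2(\R^2)$ and has a positive definite Hessian. At every point $z$,
\begin{equation}\label{range}
\nabla\Phi(z)-\eps z\in[0,E_-]\times[0,E_+],
\end{equation}
and
\begin{equation}\label{lower}
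\det D^2\Phi(z)\ge c|u(z)|^{2p+2},\qquad \p_t^2\Phi(z)\ge c|u(z)|^{p+1}.
\end{equation}
The constant $c$ does not depend on $\eps$.
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1.} Fix $z$. Since $\Psi$ is Lipschitz, the sublevel sets of $\HH(z,\cdot)$ are compact subsets of $(0,\infty)^2$. In particular a minimizer exists. By \eqref{hess} with $h=0$, every critical point of $\HH(z,\cdot)$ is a nondegenerate local minimum.

Each trajectory of $\dot r=-\nabla_r\HH(z,r)$ remains in a compact set that contains finitely many critical points, so it converges to one of them. The basins of attraction are open and disjoint, and they cover the connected set $(0,\infty)^2$. Hence there is exactly one critical point $r(z)$. By the implicit function theorem, $r(\cdot)$ is of class $C^1$.

\medskip
\noindent\textbf{Step 2.} As $\nabla_r\HH(z,r(z))=0$, we have
\[
\nabla\Phi(z)=\nabla_z\HH(z,r(z))=\int_S\nabla\Psi(z+r(z)\circ y)\rho(y)\,dy+\eps z.
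\]
Therefore $\Phi\in C^2$, and \eqref{range} follows from \eqref{Psi}. Differentiating this formula and the relation $\nabla_r\HH(z,r(z))=0$, and then applying \eqref{hess}, we find
\begin{equation}\label{Phihess}
D^2\Phi(z)[V]=D^2\HH(z,r(z))[(V,Dr(z)V)]\ge c\,(r_1r_2)^{-\sigma}\Bigl(\frac{V_1^2}{r_1^2}+\frac{V_2^2}{r_2^2}\Bigr).
\end{equation}
It follows that $\det D^2\Phi\ge c(r_1r_2)^{-2\sigma-2}$. The choice $V=(\frac12,\frac12)$, which corresponds to $\p_t$, gives $\p_t^2\Phi\ge c(r_1r_2)^{-\sigma-1}$. Since $\sigma+1=\frac{p+1}{p-1}$, the bound \eqref{amp} now yields \eqref{lower}.
\end{proof}

By Lemma~\ref{lemPsi}, $e_-=\p_x\p_1\Psi$ and $e_+=-\p_x\p_2\Psi$. The corrected characteristic modes are $\p_x\p_1\Phi$ and $-\p_x\p_2\Phi$. They satisfy exact conservation laws, and their cumulative integrals in $x$ are given by the components of $\nabla\Phi$.

\subsection{The half-space identity}
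Let $m\in\{0,1\}$. Let $\gamma\ge0$ be a smooth function with $\int\gamma\,dz=1$, each of whose derivatives is $O((1+z_1^2)^{-1}(1+z_2^2)^{-1})$. We write $\overline X:=\gamma*X$ for the convolution in $z$. This decay implies $\int\sup_x|\p^a\gamma|\,dt<\infty$ for every multi-index $a$. Consequently, if $|X|\le Ce$, then
\begin{equation}\label{unif}
\sup_{t\in\R}\|\p^a\overline X(t)\|_{L^1\cap L^\infty}\le C_{\gamma,a}E.
\end{equation}
Set
\begin{equation}\label{abphi}
\alpha:=\frac12\overline{(\p_1u)^2},\qquad \beta:=\frac12\overline{(\p_2u)^2},\qquad \phi:=\overline F,
\end{equation}
and define the interaction functional
\[
\mathcal I(t):=\int_\R\overline{e_-}(t,x)\Bigl(\int_{-\infty}^x\overline{e_+}(t,y)\,dy\Bigr)dx.
\]

\begin{Lem}\label{lemhalf}
We have $0\le\mathcal I(t)\le E_-E_+$ and
\begin{equation}\label{half}
\mathcal I'(t)+\frac12\int_\R(\alpha\beta-\phi^2)\,dx=0.
\end{equation}
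\end{Lem}

\begin{proof}
The densities $\overline{e_\pm}$ are nonnegative and have integrals $E_\pm$, which gives the bounds. They satisfy $\p_t\overline{e_\pm}+\p_x\overline{j_\pm}=0$. One integration by parts, justified by \eqref{unif}, gives
\[
\mathcal I'+\int_\R\bigl(\overline{e_-}\;\overline{j_+}-\overline{j_-}\;\overline{e_+}\bigr)dx=0.
\]
By \eqref{epm}, the integrand is
\[
\tfrac14(\alpha+\phi)(\beta-\phi)+\tfrac14(\alpha-\phi)(\beta+\phi)=\tfrac12(\alpha\beta-\phi^2).\qedhere
\]
\end{proof}

The integrand $\alpha\beta-\phi^2$ is the Jacobian of the pair of cumulative energies. So \eqref{half} computes the signed area swept out by this pair. For the corrected modes the Jacobian is positive, and we use the identity in the following local form.

\begin{Lem}\label{lemarea}
Let $m=0$. For every $L>0$,
\begin{equation}\label{area}
\int_{[-L,L]^2}\det D^2\Phi\,dz\le(E_-+2\eps L)(E_++2\eps L).
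\end{equation}
\end{Lem}

\begin{proof}
The $C^1$ map $\nabla\Phi$ is injective because $D^2\Phi$ is positive definite. The left-hand side is therefore the area of $\nabla\Phi([-L,L]^2)$, and \eqref{range} gives the bound.
\end{proof}

\section{Wave-interaction estimates for the Klein--Gordon equation}\label{sec5}
In this section $m=1$. Choose a Schwartz function $g_0\ge0$ on $\R$ with integral one and Fourier transform supported in $[-1,1]$. Let $g$ be the convolution of $g_0$ with $\pi^{-1}(1+s^2)^{-1}$. Then $g$ has integral one, its Fourier transform is supported in $[-1,1]$, and
\[
g(s)\simeq(1+s^2)^{-1},\qquad |g^{(n)}|\le C_ng.
\]
For $R\ge1$ we use the kernel $\gamma(z):=R^{-2}g(z_1/R)g(z_2/R)$. It is even and positive, and
\begin{equation}\label{gam}
|\p_i\gamma|\le CR^{-1}\gamma,\qquad |\p_1\p_2\gamma|\le CR^{-2}\gamma.
\end{equation}
Constants that depend on $R$ are denoted by $C_R$. In addition to \eqref{abphi}, set
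\[
\nu:=\overline{|u|^{p+1}},\qquad \chi:=\frac12\overline Q,\qquad \psi:=\chi-\phi,\qquad D:=\alpha\beta-\chi^2.
\]
By the Cauchy--Schwarz inequality, $D\ge0$. Averaging \eqref{cons} and \eqref{vir}, and using $u^2=2F-\theta|u|^{p+1}$, we get
\begin{equation}\label{avg}
\p_1\phi=-\p_2\alpha,\qquad \p_2\phi=-\p_1\beta,\qquad \psi=\frac{1-\theta}2\nu+\frac12\p_1\p_2\phi-\frac\theta4\p_1\p_2\nu.
\end{equation}
The main error term below is $\p_1\phi\,\p_2\phi$, for which we need only an upper bound.

\begin{Lem}\label{lemerr}
At every point,
\begin{equation}\label{err}
\p_1\phi\,\p_2\phi\le CR^{-2}(D+\psi^2)+\frac12|\nabla\psi|^2.
\end{equation}
\end{Lem}

\begin{proof}
Fix a point $z$. There are three cases.

If $\chi\le0$, then $|\psi|\ge\phi$. By \eqref{gam},
\[
|\p_1\phi\,\p_2\phi|\le CR^{-2}\phi^2\le CR^{-2}\psi^2.
\]

If $0<\chi\le\frac12\sqrt{\alpha\beta}$, then $D\ge\frac34\alpha\beta$. By \eqref{avg} and \eqref{gam},
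\[
|\p_1\phi\,\p_2\phi|=|\p_2\alpha\,\p_1\beta|\le CR^{-2}\alpha\beta\le CR^{-2}D.
\]

Suppose finally that $\chi>\frac12\sqrt{\alpha\beta}$. By symmetry in the indices $1$ and $2$, we may assume $\alpha\le\beta$ at $z$. The constant $\lambda:=\chi(z)/\beta(z)$ then satisfies
\[
0<\lambda\le1,\qquad \frac\alpha\beta\le\sqrt{\frac\alpha\beta}\le2\lambda.
\]
Let $\omega:=\p_1u-\lambda\p_2u$. At the point $z$,
\[
\overline{\omega^2}=2\alpha-4\lambda\chi+2\lambda^2\beta=\frac{2D}\beta.
\]
Convolve the identity $\frac12(\p_1u)^2=\frac\lambda2Q+\frac12\omega\,\p_1u$ with $\p_2\gamma$. By \eqref{gam} and Cauchy--Schwarz, we obtain at $z$
\[
\p_2\alpha=\lambda\p_2\chi+\mathcal R,\qquad \mathcal R^2\le CR^{-2}\alpha\,\overline{\omega^2}\le CR^{-2}\lambda D.
\]
Since $\p_1\phi=-\p_2\alpha$ and $\chi=\phi+\psi$, it follows that
\begin{align*}
\p_1\phi\,\p_2\phi&=-\lambda(\p_2\phi)^2-(\lambda\p_2\psi+\mathcal R)\,\p_2\phi\\
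&\le\frac{(\lambda\p_2\psi+\mathcal R)^2}{4\lambda}\le\frac12(\p_2\psi)^2+CR^{-2}D.\qedhere
\end{align*}
\end{proof}

\begin{Prop}\label{propKG}
There is $R\ge1$, depending only on $p$, such that
\begin{equation}\label{KGint}
\iint_{\R^2}\bigl(D+\psi^2+\phi\nu\bigr)\,dx\,dt\le CE^2.
\end{equation}
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1.} By the definitions of $D$ and $\psi$,
\[
\alpha\beta-\phi^2=D+\psi^2+2\phi\psi.
\]
The last identity in \eqref{avg} gives
\[
2\phi\psi=(1-\theta)\phi\nu-\frac\theta2\phi\,\p_1\p_2\nu+\p_1(\phi\,\p_2\phi)-\p_1\phi\,\p_2\phi.
\]
By \eqref{gam}, $|\p_1\p_2\nu|\le CR^{-2}\nu$. Hence, by Lemma~\ref{lemerr}, for all sufficiently large $R$,
\begin{equation}\label{point}
\alpha\beta-\phi^2\ge\frac12(D+\psi^2)+\frac{1-\theta}2\phi\nu-\frac12|\nabla\psi|^2+\p_1(\phi\,\p_2\phi).
\end{equation}

\medskip
\noindent\textbf{Step 2.} Let $\zeta_0$ be a real Schwartz function with $\zeta_0(0)=1$ and Fourier transform supported in $[-1,1]$. Put $\zeta(t):=\zeta_0(t/T)$, where $T\ge R$. By \eqref{unif}, every term of \eqref{point} is integrable against $\zeta^2$. Lemma~\ref{lemhalf} gives
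\begin{equation}\label{b1}
\iint\zeta^2(\alpha\beta-\phi^2)\,dx\,dt=4\int_\R\zeta\zeta'\,\mathcal I\,dt\le CE^2.
\end{equation}
Integration by parts and \eqref{unif} give
\begin{equation}\label{b2}
\Bigl|\iint\zeta^2\p_1(\phi\,\p_2\phi)\,dx\,dt\Bigr|=2\Bigl|\iint\zeta\zeta'\phi\,\p_2\phi\,dx\,dt\Bigr|\le C_RE^2.
\end{equation}

\medskip
\noindent\textbf{Step 3.} The Fourier transform in $z$ of $\psi=\gamma*(\frac12Q-F)$ is supported in $[-1/R,1/R]^2$. Since $t=z_1+z_2$ and $T\ge R$, the function $\zeta\psi\in L^2(\R^2)$ has Fourier transform supported in $[-2/R,2/R]^2$. Plancherel's theorem yields
\[
\|\nabla(\zeta\psi)\|_{L^2}^2\le8R^{-2}\|\zeta\psi\|_{L^2}^2.
\]
Writing $\zeta\p_i\psi=\p_i(\zeta\psi)-\zeta'\psi$ and using \eqref{unif} for the second term, we obtain
\begin{equation}\label{b3}
\iint\zeta^2|\nabla\psi|^2\,dx\,dt\le16R^{-2}\iint\zeta^2\psi^2\,dx\,dt+C_RE^2.
\end{equation}

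\medskip
\noindent\textbf{Step 4.} Fix $R\ge6$ for which \eqref{point} holds. Multiply \eqref{point} by $\zeta^2$, integrate, and use \eqref{b1}--\eqref{b3}. This gives
\[
\iint\zeta^2\Bigl(\frac12D+\frac14\psi^2+\frac{1-\theta}2\phi\nu\Bigr)dx\,dt\le CE^2,
\]
uniformly in $T$. Letting $T\to\infty$ and applying Fatou's lemma proves \eqref{KGint}.
\end{proof}

\section{Proof of Theorems \ref{thmW} and \ref{thmKG}}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thmW}]
By \eqref{lower} and \eqref{area}, for all $\eps,L>0$,
\[
c\int_{[-L,L]^2}|u|^{2p+2}\,dz\le(E_-+2\eps L)(E_++2\eps L).
\]
Letting first $\eps\to0$ and then $L\to\infty$, we obtain
\begin{equation}\label{L2p2}
\iint_{\R^2}|u|^{2p+2}\,dx\,dt\le CE_-E_+.
\end{equation}
To bound $Q$, apply Lemma~\ref{lemhalf} with a compactly supported mollifier $\gamma$. Young's convolution inequality and \eqref{L2p2} give
\[
\iint\alpha\beta\,dx\,dt\le2E_-E_++\iint F^2\,dx\,dt\le CE_-E_+.
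\]
As the mollifier concentrates, $\alpha\beta\to\frac14Q^2$ almost everywhere. Fatou's lemma and the identity $4E_-E_+=E^2-P^2$ complete the proof of \eqref{main1}.

Next, fix $x$. Since $\p_t=\frac12(\p_1+\p_2)$, it follows from \eqref{lower} and \eqref{range} that
\[
c\int_{-T}^T|u(t,x)|^{p+1}\,dt\le\p_t\Phi(T,x)-\p_t\Phi(-T,x)\le\frac E2+\eps T.
\]
Letting $\eps\to0$ and then $T\to\infty$ bounds the first term in \eqref{main2}. By \eqref{Psi}, we have $e=2F+2\p_t^2\Psi$ and $0\le\p_t\Psi\le E/2$. Hence, for almost every $x$,
\[
\int_\R e(t,x)\,dt\le2\int_\R F(u(t,x))\,dt+E\le CE.
\]
This proves \eqref{main2}.

Finally, \eqref{interp} with $q=2p+2$ and \eqref{L2p2} give
\[
\int_\R\|u(t)\|_{L^\infty}^{2p+4}\,dt\le CE\iint_{\R^2}|u|^{2p+2}\,dx\,dt\le CE^3.
\]
H\"older's inequality in time yields the second estimate in \eqref{main3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmKG}]
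We may assume $E>0$. Let $\gamma$ be the kernel of Section~\ref{sec5}, with $R$ as in Proposition~\ref{propKG}. Since $\gamma$ is even and $F\ge\frac12u^2$,
\begin{equation}\label{two}
\iint|u|^{p+1}\,(\gamma*\gamma*u^2)\,dx\,dt\le2\iint\phi\nu\,dx\,dt\le CE^2.
\end{equation}
Fix $z$. By \eqref{interp}, there is a small constant $c_0\le1$ such that
\[
|u(z')|\ge\frac12|u(z)|\qquad\text{whenever}\qquad|z'-z|\le\ell:=\frac{c_0\,u(z)^2}E.
\]
We have $\ell\le1$, because $\|u(t)\|_{L^\infty}^2\le\|u(t)\|_{L^2}\|u_x(t)\|_{L^2}\le E$. As $\gamma*\gamma\ge c$ on the unit disk,
\[
(\gamma*\gamma*u^2)(z)\ge c\,u(z)^2\ell^2\ge cE^{-2}u(z)^6.
\]
Substituting this into \eqref{two} gives the first estimate in \eqref{main4}. The second follows from \eqref{interp} with $q=p+7$.

By \eqref{interp}, the function $t\mapsto\|u(t)\|_{L^\infty}$ is uniformly continuous. It belongs to $L^{p+9}(\R)$, so it tends to zero as $t\to\pm\infty$. Interpolation with $\|u(t)\|_{L^2}^2\le2E$ gives the decay in $L^q$ for every $q>2$.
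\end{proof}

\begin{thebibliography}{99}

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles} (1987), Exp.~XVI.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 62 (2009), 920--968.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.

\bibitem{Del} J.-M. Delort, Existence globale et comportement asymptotique pour l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 34 (2001), 1--61.

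\bibitem{Dod} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, \emph{Adv. Math.} 285 (2015), 1589--1618.

\bibitem{Glimm} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965), 697--715.

\bibitem{HHLX} M. He, F. Huang, L. Liu and L. Xu, Time-decay rates toward rarefaction waves for the one-dimensional isentropic compressible Navier--Stokes equations, arXiv:2611.01956 (2026).

\bibitem{HHLX2} M. He, F. Huang, L. Liu and L. Xu, Asymptotic stability and $L^p$ time-decay rates of rarefaction waves for systems of viscous conservation laws, arXiv:2611.03732 (2026).

\bibitem{IT} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, \emph{Forum Math. Pi} 11 (2023), e31.

\bibitem{LS} H. Lindblad and A. Soffer, A remark on long range scattering for the nonlinear Klein--Gordon equation, \emph{J. Hyperbolic Differ. Equ.} 2 (2005), 77--89.

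\bibitem{LT} H. Lindblad and T. Tao, Asymptotic decay for a one-dimensional nonlinear wave equation, \emph{Anal. PDE} 5 (2012), 411--422.

\bibitem{Mor} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968), 291--296.

\bibitem{Nak} K. Nakanishi, Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, \emph{J. Funct. Anal.} 169 (1999), 201--225.

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 261--290.

\bibitem{Serre} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem{Shen} R. Shen, arXiv preprint on the long-time distribution of energy for the one-dimensional defocusing wave equation (2021); cited from memory.

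\bibitem{Str} W. A. Strauss, \emph{Nonlinear Wave Equations}, CBMS Regional Conference Series in Mathematics 73, American Mathematical Society, 1989.

\bibitem{Vis} N. Visciglia, On the decay of solutions to a class of defocusing NLS, \emph{Math. Res. Lett.} 16 (2009), 919--926.

\bibitem{WY} D. Wei and S. Yang, Asymptotic decay for defocusing semilinear wave equations in $\R^{1+1}$, \emph{Ann. PDE} 7 (2021), Paper No.~9.

\end{thebibliography}

\end{document}
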